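\documentclass[preprint,11pt]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}
\title{The relaxation bound and linear strong cosmic censorship for
Kerr--de Sitter black holes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strong cosmic censorship in de Sitter space is tested by comparing the
slowest damping rate of a black hole with the surface gravity
$\kappa_-$ of its Cauchy horizon. Hod has argued on thermodynamic
grounds that this rate is at most $\kappa_+/2\leq\kappa_-/2$, where
$\kappa_+$ belongs to the event horizon. We derive the strict form of
both inequalities from the scalar wave equation, for every
nondegenerate Kerr--de Sitter (Myers--Perry--de Sitter) black hole, in
every dimension $D\geq4$ and with arbitrary spins. We then prove that
generic smooth scalar waves have infinite local energy at the Cauchy
horizon. This holds for all doubly spinning black holes in five
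dimensions, and for all but isolated values of the overall rotation in
every other dimension.
\end{abstract}
\maketitle

The singularity theorems \cite{HawPen} show that classical evolution
inside a black hole comes to an end, but they do not say how. It may
end at a singular boundary. It may also end at a smooth Cauchy horizon,
beyond which the initial data no longer determine the solution.
Penrose's strong cosmic censorship conjecture \cite{Pen} says that the
second outcome is not generic. Its standard linear version asks that a
scalar wave with generic smooth data fail to be in $H^1_{\rm loc}$ at
the Cauchy horizon.

With a positive cosmological constant, two exponential effects have to
be compared:
\newline
(1) Outside the black hole, a quasinormal mode proportional to
$e^{-i\omega t}$ is damped at the rate $-{\rm Im}\,\omega$.
\newline
(2) Inside, radiation running along the Cauchy horizon is blue-shifted
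at the rate $\kappa_-$.
\newline
The comparison is expressed by the ratio \cite{HV,CCDHJ}
\begin{equation}\label{Gamma}
\Gamma=\frac{\inf(-{\rm Im}\,\omega)}{\kappa_-}\ ,
\end{equation}
where the infimum runs over the damped modes. Censorship is expected to
hold when $\Gamma<1/2$.

Hod \cite{Hod20} argued that $\Gamma\leq1/2$ for all dynamically formed
black holes. He combined his relaxation bound
$\inf(-{\rm Im}\,\omega)\leq\kappa_+/2$, obtained in \cite{Hod07} from
the generalized second law, with $\kappa_+\leq\kappa_-$. That argument
does not use the wave equation, and for nearly extremal charged black
holes its conclusion disagrees with numerical spectra
\cite{CCDHJ,DRScharged}.

For vacuum black holes the evidence is favorable. In four dimensions it
comes from the corotating photon orbit and from numerical spectra
\cite{DERS,Hod18}. Rahman et al.\ \cite{Rahman} studied equatorial
photon orbits in higher dimensions. The closest earlier work is that of
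Davey, Dias, Rodgers and Santos \cite{Davey}. Using numerics and
analytic approximations, they found $\Gamma\leq1/2$ for equal spins in
odd dimensions $D\leq11$, and they suggested that this might extend to
all Myers--Perry--de Sitter solutions. On the rigorous side,
photon-sphere modes have been constructed for static and slowly
rotating four-dimensional black holes \cite{SBZ,Dyatlov}, and blow-up
in $H^1$ has been proved in four dimensions for rough initial data
\cite{DSR}.

A general proof has to do two things. It has to produce exact, slowly
damped modes throughout a parameter space that grows with $D$. It also
has to show that such a mode really is singular at the Cauchy horizon.
The second step is not automatic: in the BTZ black hole the singular
part of the slowest modes vanishes identically \cite{BTZ}, and the same
possibility has been examined in de Sitter space \cite{Interior}. We
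carry out both steps below, without numerical input.

{\it The spacetimes and the results.---}
Let $D\geq4$ and $n=\lfloor D/2\rfloor$. Introduce direction cosines
$\nu_1,\dots,\nu_n$ with $\sum\nu_i^2=1$, angles $\varphi_i$, and spins
$a_1\geq\dots\geq a_n\geq0$. In even $D$ there is no angle $\varphi_n$,
and we set $a_n=0$ and $w_n=1/2$. All other weights $w_i$ equal $1$.
Let $\lambda>0$ be the inverse square of the de Sitter radius. Write
$x=r^2$, $b_i=a_i^2$, $a=a_1$, $b=b_1$, $\Xi=1+\lambda b$, and
\begin{equation}\label{defs}
Q=(x+b)(1-\lambda x),\quad U=\prod_{j=2}^n(x+b_j)^{w_j},\quad
f=\frac{2M}{U},\quad \Delta=Q-xf,\quad V=\frac{QU}{x}.
\end{equation}
The metric of Gibbons, L\"u, Page and Pope \cite{GLPP}, with their
angles shifted by $\lambda a_it$, is
\begin{align}\label{metric}
ds^2={}&-W(1-\lambda x)dt^2
+\frac{2M}{{\cal U}}\Big(Wdt-\sum_i\frac{a_i\nu_i^2d\varphi_i}{1+\lambda b_i}\Big)^2
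+\frac{{\cal U}\,dr^2}{V-2M}\nonumber\\
&+\sum_i\frac{x+b_i}{1+\lambda b_i}(d\nu_i^2+\nu_i^2d\varphi_i^2)
+\frac{\lambda}{W(1-\lambda x)}
\Big(\sum_i\frac{x+b_i}{1+\lambda b_i}\nu_id\nu_i\Big)^2,
\end{align}
where $W=\sum_i\nu_i^2/(1+\lambda b_i)$ and
${\cal U}=(x+b)U\sum_i\nu_i^2/(x+b_i)$.

The horizons are the roots of $V=2M$, that is, of $\Delta=0$. They are
governed by
\begin{equation}\label{h}
h(x)=\frac{xV'}{V}=\sum_{i=1}^n\frac{w_ix}{x+b_i}-\frac1{1-\lambda x}\ ,
\end{equation}
which is strictly concave on $(0,1/\lambda)$. We label a black hole by
$\lambda$, its spins, and its event horizon $x_+\in(0,1/\lambda)$, so
that $2M=V(x_+)$. We call it {\it nondegenerate} if $h(x_+)>0$.

By concavity there is then exactly one root $x_c\in(x_+,1/\lambda)$,
the cosmological horizon. If all $\lfloor(D-1)/2\rfloor$ spins are
nonzero, then $V\to\infty$ as $x\to0$, and there is exactly one root
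$x_-\in(0,x_+)$, the Cauchy horizon. At these two roots $h<0$. The
surface gravity of a horizon is \cite{GLPP}
\begin{equation}\label{kappa}
\kappa=\frac{(1-\lambda x)|h|}{r}=\frac{r|\Delta'|}{x+b}\ ,
\end{equation}
where a prime on a function of $x$ means $d/dx$.

Ingoing (upper sign) and outgoing (lower sign) coordinates are given by
\begin{equation}\label{EF}
dv,\,du=dt\pm\frac{x+b}{\Delta}\,dr,\qquad
d\varphi_i^\pm=d\varphi_i\pm\frac{a_iQ}{(x+b_i)\Delta}\,dr .
\end{equation}
The ingoing chart covers the future event horizon. Outgoing charts
cover the future cosmological horizon and the Cauchy horizon
${\cal CH}$ at $v=\infty$. We study $\Box\psi=\mu^2\psi$ for any fixed
real $\mu^2$, including zero. A quasinormal mode is a nonzero solution
with $\partial_t\psi=-i\omega\psi$ that is smooth across the future
event and cosmological horizons.

\medskip\noindent
{\bf Theorem 1.} {\it For every nondegenerate black hole in $D\geq4$
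dimensions there are real constants $\Omega>0$, $\sigma_1$ and $\gamma$
such that, for all large integers $m$, there is a quasinormal mode with
\begin{equation}\label{freq}
\omega_m=m\Omega+\sigma_1-\frac{i\gamma}2+o(1),\qquad 0<\gamma<\kappa_+ .
\end{equation}
If all spins are nonzero, then $\kappa_+<\kappa_-$, and hence
$\Gamma<1/2$.}

\medskip
Now take a nondegenerate black hole with all spins nonzero, and
multiply the spins by a common factor $\tau$, keeping $\lambda$ and
$x_+$ fixed. Since $h(x_+)$ decreases with $\tau$, this family is
nondegenerate precisely on an interval $0\leq\tau<\tau_{\max}$.

\medskip\noindent
{\bf Theorem 2.} {\it There is a set $E$, finite in each interval
$(0,\tau_1]$ with $\tau_1<\tau_{\max}$ and empty if $D=5$, such that
the following holds for all $\tau\in(0,\tau_{\max})\setminus E$.

(a) Some quasinormal mode has infinite $H^1$ norm near every point of
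${\cal CH}$.

(b) Let $\Sigma$ be a compact spacelike hypersurface with boundary in
$\{r>r_-\}$, for instance a slice crossing the future event and
cosmological horizons. Let ${\cal C}\subset{\cal CH}$ be an open set
with a one-sided neighborhood in the future domain of dependence of
$\Sigma$. For a residual set of smooth data on $\Sigma$, the solution
has infinite $H^1$ norm near every point of ${\cal C}$.}

\medskip
{\it The two surface gravities.---}
We first prove $\kappa_+<\kappa_-$, which is known in four dimensions
\cite{Chambers,DSR}. Put $s=x_+/x_->1$ and $h_\pm=h(x_\pm)$. Since
$V(x_-)=V(x_+)$, we have $\int_{x_-}^{x_+}h\,dx/x=0$. The concave
function $h$ lies above its chord, and integrating the chord gives
\[
h_+\,(s-1-\ln s)<|h_-|\,(s\ln s-s+1).
\]
The elementary inequality $\sqrt s\,\ln s<s-1$, multiplied by
$1+\sqrt s$, reads $s\ln s-s+1<\sqrt s\,(s-1-\ln s)$. Therefore
$h_+/r_+<|h_-|/r_-$, and (\ref{kappa}) yields
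\begin{equation}\label{kk}
\frac{\kappa_+}{\kappa_-}<\frac{1-\lambda x_+}{1-\lambda x_-}<1 .
\end{equation}

{\it The photon orbit.---}
Let $\alpha$ be the maximum of $(a+\sqrt\Delta)/x$ on $[x_+,x_c]$.
Since $\sqrt\Delta$ has infinite slope at both ends, the maximum is
attained at an interior point $x_0$, and $\alpha x_+>a$. Define the
decreasing linear function
\begin{equation}\label{ell}
\ell(x)=\frac{Q-(\alpha x-a)^2}{x}
=1-\lambda b+2a\alpha-(\lambda+\alpha^2)x .
\end{equation}
Then $f-\ell=[(\alpha x-a)^2-\Delta]/x$ is nonnegative on $[x_+,x_c]$
and vanishes at $x_0$. Thus $\ell$ is the tangent at $x_0$ to the
strictly convex function $f$. It follows that $x_0$ is unique and that
\begin{equation}\label{g}
f-\ell=(x-x_0)^2g(x),\qquad \Delta=(\alpha x-a)^2-x(x-x_0)^2g(x),
\end{equation}
where the divided difference $g(x)=f[x,x_0,x_0]$ is positive for $x>0$.
Set
\begin{equation}\label{gamma}
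p=\alpha x_0-a=\sqrt{\Delta(x_0)},\qquad
\Omega=\frac{\alpha-\lambda a}{1+a\alpha},\qquad
\gamma=\frac{2p\sqrt{g(x_0)}}{1+a\alpha}.
\end{equation}
We have $\Omega>0$ because $\alpha>a/x_+\geq\lambda a$. The equations
$f=\ell$, $f'=\ell'$ for $(\alpha,x_0)$ have Jacobian
$2pf''(x_0)\neq0$, so all these quantities are analytic in the
black-hole parameters. Geometrically, $\Omega$ and $\gamma$ are the
angular velocity and the Lyapunov exponent of the corotating photon
orbit in the plane of largest spin. We do not rely on the usual
correspondence between such orbits and modes \cite{Lyap}.

To prove $\gamma<\kappa_+$ we need one property of $g$:
\begin{equation}\label{eta}
\eta(x)\equiv-\frac{g'}{g}\geq\frac1{2(x+b)}\ .
\end{equation}
For $D\geq5$, the function $\tilde f=(x+b_2)f$ is a product of
completely monotone functions, so $\tilde f'''\leq0$. The Leibniz rule
for divided differences gives $(x+b_2)g=\tilde f[x,x_0,x_0]-f'(x_0)$,
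which is therefore nonincreasing. Hence
$\eta\geq1/(x+b_2)\geq1/(x+b)$. For $D=4$ we have $f=2M/r$, and
$rg=M(r+2r_0)/[r_0^3(r+r_0)^2]$ is decreasing. Hence $\eta\geq1/(2x)$.
This proves (\ref{eta}).

Let $d_1=x_0-x_+$ and $d_2=x_+-a/\alpha$. Both are positive, and
$p=\alpha(d_1+d_2)$. At $x_+$, Eq.~(\ref{g}) gives
\[
\alpha d_2=d_1\sqrt{x_+g(x_+)},\qquad
\Delta'(x_+)=\alpha^2d_2^2\Big[\frac2{d_1}+\frac2{d_2}
+\eta(x_+)-\frac1{x_+}\Big].
\]
With (\ref{kappa}) and (\ref{gamma}) we obtain the exact formula
\begin{equation}\label{ratio}
\frac{\kappa_+}{\gamma}=\frac{x_+(1+a\alpha)}{x_++b}\;
\sqrt{\frac{g(x_+)}{g(x_0)}}\;
\Big[1-\frac{d_1d_2}{2(d_1+d_2)}\Big(\frac1{x_+}-\eta(x_+)\Big)\Big].
\end{equation}
We bound its three factors in terms of
\[
A=\frac{b\,d_2}{2x_+(x_++b)}\in\Big[0,\frac12\Big),\qquad
B=\frac{d_1}{4(x_0+b)}\in\Big(0,\frac14\Big).
\]
The inverse of the first factor is
$1-a\alpha d_2/[x_+(1+a\alpha)]$. This is at most $1-2A$, because
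$a\alpha\geq b/x_+$. By (\ref{eta}), the inverse of the second factor
is at most $(1-4B)^{1/4}<1-B$. For the third factor, (\ref{eta}) gives
\[
\frac1{x_+}-\eta(x_+)\leq\frac{b}{x_+(x_++b)}+\frac1{2(x_++b)}\ .
\]
Use $d_1d_2/(d_1+d_2)\leq d_2$ on the first term. On the second use
$d_1d_2/(d_1+d_2)\leq d_1(x_++b)/(x_0+b)$, which follows from
$d_2\leq x_++b$. The third factor is then at least
$1-A-B\geq(1-2A)(1-B)$. The product exceeds one, so
\begin{equation}\label{gk}
\gamma<\kappa_+ .
\end{equation}

When there is a Cauchy horizon, (\ref{g}) gives $\Delta(a/\alpha)<0$,
so that
\begin{equation}\label{between}
x_-<a/\alpha<x_+ .
\end{equation}
As $x_-$ and $x_+$ merge at an extremal black hole, $d_2$ and $d_1$
tend to zero and (\ref{ratio}) tends to one. The constant in (\ref{gk})
is therefore optimal.

{\it The angular function.---}
Let $x_1,\dots,x_{n-1}\in[-b,0]$ be the roots of the monic polynomial
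$\sum_i\nu_i^2\prod_{j\neq i}(X+b_j)$ in $X$, and put $x_n=x$. For a
wave proportional to $e^{-i\omega t+im\varphi_1}$ and independent of
the other angles, define
\begin{gather}
P=(x+b)\omega-am(1-\lambda x),\qquad c=m-a\omega,\qquad
Y_0^2=\Xi\big[m^2(1-\lambda x)-\omega^2(x+b)\big],\nonumber\\
F=\frac{P^2-c^2\Delta}{x}=c^2f-Y_0^2,\qquad
{\cal L}=\frac4U\,\partial_xU\Delta\,\partial_x+\frac F\Delta\ .\label{L}
\end{gather}
Let ${\cal L}^0$ be ${\cal L}$ with $M=0$. For distinct $b_i$, the wave
operator has the separated form found by Frolov, Krtou\v s and
Kubiz\v n\'ak \cite{FKK}. In our variables it reads \cite{Notebox}
\begin{equation}\label{box}
\Box=\sum_{l=1}^n
\frac{\prod_{j\geq2}(x_l+b_j)}{\prod_{l'\neq l}(x_l-x_{l'})}\,{\cal L}_l\ ,
\end{equation}
where ${\cal L}_n={\cal L}$, and ${\cal L}_l$ is ${\cal L}^0$ acting on
$x_l$ for $l<n$. By Lagrange interpolation,
$e^{-i\omega t+im\varphi_1}R(x)\prod_{l<n}S(x_l)$ solves
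$\Box\psi=\mu^2\psi$ whenever
\begin{equation}\label{sep}
{\cal L}R=KR,\qquad {\cal L}^0S=KS,\qquad
K=\mu^2+\sum_{j\geq2}\frac{k_j}{x+b_j}\ ,
\end{equation}
for some constants $k_j$.

From now on $\omega=m\Omega+\sigma$, with $\sigma$ in a fixed bounded
subset of $\mathbb C$ and $m$ large. All estimates are uniform on
compact families of nondegenerate black holes. With
$c_0=1-a\Omega=\Xi/(1+a\alpha)$, substitution gives
\begin{equation}\label{lead}
P=mc_0(\alpha x-a)+O(1),\qquad Y_0^2=m^2c_0^2\,\ell(x)+O(m).
\end{equation}

Put $Y=2QS'/S$ and choose $k_j=2w_jY(-b_j)$. The equation for $S$
becomes
\begin{equation}\label{ric}
2QY'+Y^2+2Q\,{\cal D}Y=Y_0^2+\mu^2Q,\qquad
{\cal D}Y=\sum_{j\geq2}w_j\,\frac{Y(x)-Y(-b_j)}{x+b_j}\ .
\end{equation}
Since $\ell$ decreases and $\ell(x_0)=f(x_0)>0$, it is positive for
$x\leq0$. We may therefore fix a thin, bounded, convex complex
neighborhood ${\cal O}$ of a real interval containing $[-b,0]$, on
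whose closure $Y_0=mc_0\sqrt\ell+O(1)$ is holomorphic and
$\Phi=Y_0/(1-\lambda x)$ obeys ${\rm Re}\,\Phi\geq\varepsilon m$ for
some $\varepsilon>0$. On bounded holomorphic functions on ${\cal O}$,
the operator ${\cal D}$ is bounded in the supremum norm, whether or not
some of the $b_j$ coincide.

With $Y=Y_0+Z$, Eq.~(\ref{ric}) reads
\[
QZ'+Y_0Z=G(Z)\equiv\tfrac12(\mu^2Q-Z^2)-QY_0'-Q\,{\cal D}(Y_0+Z).
\]
Integrating along the segment $x(s)=-b+s(x+b)$ turns this into the
fixed-point problem
\begin{equation}\label{fix}
Z(x)=\int_0^1\exp\Big(-\int_s^1\Phi(x(s'))\frac{ds'}{s'}\Big)
\frac{G(Z)(x(s))}{1-\lambda x(s)}\,\frac{ds}{s}\ .
\end{equation}
The exponential has modulus at most $s^{\varepsilon m}$, so the right
side is bounded by $C\|G\|/m$. On a ball of fixed radius, $G$ is $O(m)$
and has Lipschitz constant $O(1)$. Thus (\ref{fix}) is a contraction on
a sufficiently large fixed ball when $m$ is large. Its solution
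$Z=O(1)$ is analytic in $\omega$ and in the parameters, and
\begin{equation}\label{kj}
k_j=2w_j\,mc_0\sqrt{\ell(-b_j)}+O(1).
\end{equation}

Evaluating (\ref{ric}) at $x=-b$ gives $Y(-b)=\Xi m$. Hence
$S=(x+b)^{m/2}\tilde S$, where $\tilde S$ is holomorphic and nowhere
zero on ${\cal O}$. We normalize it by $\tilde S(0)=1$. Since
$\prod_{l<n}(x_l+b)=\nu_1^2\prod_{j\geq2}(b-b_j)$, the angular factor
is, up to a constant,
\begin{equation}\label{Theta}
\Theta=\nu_1^m\prod_{l<n}\tilde S(x_l).
\end{equation}
The product is a symmetric holomorphic function of the roots $x_l$, so
it is analytic in the $\nu_i^2$ and the $b_i$. Therefore
$e^{im\varphi_1}\Theta$ is smooth on the sphere, and
\begin{equation}\label{mode}
\psi=e^{-i\omega t+im\varphi_1}\,\Theta\,R(x)
\end{equation}
solves the wave equation whenever ${\cal L}R=KR$. By continuity in the
parameters, this remains true when spins coincide or vanish.

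{\it The quasinormal modes.---}
Each horizon is a regular singular point of the radial equation, with
local solutions
\begin{equation}\label{frob}
R=\exp\Big(\pm i\int\frac{P\,dr}{\Delta}\Big)\times(\text{analytic}).
\end{equation}
By (\ref{EF}), smoothness of (\ref{mode}) selects the lower sign at
$x_+$, and the upper sign at $x_c$ and at ${\cal CH}$. We impose the
conditions at $x_+$ and $x_c$ by complex scaling, as in \cite{SBZ}.

Define $y$ by $dy=dx/(2\Delta)$ and $y(x_0)=0$, so that the exterior is
the real $y$-axis. The function $X=U^{1/2}R$ satisfies
\begin{equation}\label{schr}
X_{yy}+{\cal V}X=0,\qquad
{\cal V}=m^2F_0+m(\sigma F_1-\Delta K_1)+O(1),
\end{equation}
uniformly on a complex neighborhood of $[x_+,x_c]$. Here, by (\ref{L}),
(\ref{lead}) and (\ref{kj}),
\[
F_0=c_0^2(f-\ell),\qquad
F_1=\frac{2c_0}{x}\big[(\alpha x-a)(x+b)+a\Delta\big],\qquad
K_1=2c_0\sum_{j\geq2}\frac{w_j\sqrt{\ell(-b_j)}}{x+b_j}\ .
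\]
In particular $K_1(x_0)$ is real and $F_1(x_0)=2\Xi p$. Near $y=0$ we
have $F_0=J^2y^2+O(y^3)$, with $J=2c_0p^2\sqrt{g(x_0)}$.

Near a horizon $x_H$, the difference $x-x_H$ is a holomorphic function
of $e^{2\Delta'(x_H)y}$. So $x(y)$ extends holomorphically to a narrow
double sector around the real axis, and it approaches the horizons
exponentially there. In this sector $y\,\partial_y\ln F_0$ is bounded.
On the real axis it is nonnegative, because $f-\ell$ is convex with its
minimum at $x_0$. On the line $y=e^{i\theta}s$, Cauchy's estimates give
\[
\arg F_0=\theta\,s\,\partial_s\ln F_0(s)+O(\theta^2),
\]
uniformly in real $s\neq0$. We can thus fix a small $\theta>0$ for
which, on this line,
\begin{equation}\label{sector}
\theta\leq\arg(e^{2i\theta}F_0)\leq\pi/4,\qquad
|F_0|\geq\varepsilon\min(s^2,1).
\end{equation}

Put $\xi=\sqrt m\,s$. The equation becomes $X_{\xi\xi}+q_mX=0$, where
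$q_m=e^{2i\theta}{\cal V}/m$ converges locally uniformly to
\begin{equation}\label{qinf}
q_\infty=e^{4i\theta}J^2\xi^2
+e^{2i\theta}\big[2\Xi p\,\sigma-p^2K_1(x_0)\big].
\end{equation}
By (\ref{sector}) there are $\xi_0$ and $\varepsilon'>0$ such that
$|q_m|\geq1$ and ${\rm Im}\,q_m\geq\varepsilon'|q_m|$ for all
$|\xi|\geq\xi_0$ and all large $m$, including $m=\infty$.

The solution that is smooth across $x_c$ behaves as $e^{iPy/r_c}$. By
(\ref{lead}), $P(x_c)$ is a positive multiple of $m$ up to $O(1)$, so
this solution decays exponentially as $\xi\to+\infty$. Multiply its
equation by $\bar X$ and integrate over $(\xi_0,\infty)$. Taking first
the imaginary part and then the real part gives
\begin{equation}\label{energy}
\|X\|_{H^1(\xi_0,\infty)}^2\leq C\,|X(\xi_0)X_\xi(\xi_0)| .
\end{equation}
Hence $X(\xi_0)\neq0$, and we normalize $X(\xi_0)=1$. The differential
equation on $(\xi_0,\xi_0+1)$ bounds $|X_\xi(\xi_0)|$ by
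$C\|X\|_{H^1}$, so $\|X\|_{H^1}$ is bounded independently of $m$.

Every subsequential limit is an $H^1(\xi_0,\infty)$ solution of the
equation with potential $q_\infty$ and has $X(\xi_0)=1$. By
(\ref{energy}) there is only one such solution. The normalized
solutions therefore converge to it in $C^1_{\rm loc}$. The argument
applies along any convergent sequence of $\sigma$ and of the
parameters, so the convergence is uniform in both. The same reasoning
applies as $\xi\to-\infty$ to the solution that is smooth across $x_+$,
which behaves as $e^{-iPy/r_+}$ with ${\rm Re}\,P(x_+)>0$ of order $m$.

The Wronskian of the two normalized solutions is holomorphic in
$\sigma$, and it converges uniformly to the Wronskian of the limiting
oscillator. That oscillator has the decaying solution
$X_0=\exp(iJe^{2i\theta}\xi^2/2)$ when the bracket in (\ref{qinf})
equals $-iJ$, that is, at
\begin{equation}\label{sigma0}
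\sigma_0=\frac{pK_1(x_0)}{2\Xi}-\frac{iJ}{2\Xi p}
=\sigma_1-\frac{i\gamma}{2}\ .
\end{equation}
This zero is simple, since the $\sigma$-derivative of the limiting
Wronskian is a nonzero multiple of the Gaussian integral
$\int X_0^2\,d\xi\neq0$. By Hurwitz's theorem, for large $m$ the exact
Wronskian has exactly one zero $\sigma_m$ in a small fixed disc about
$\sigma_0$. The zero is simple, and $\sigma_m\to\sigma_0$. It gives a
quasinormal mode with frequency $\omega_m=m\Omega+\sigma_m$. Together
with (\ref{kk}) and (\ref{gk}), this proves Theorem~1.

The solutions (\ref{frob}) at $x_+$ and $x_c$ are analytic in $\omega$
and in the parameters. By the implicit function theorem, $\omega_m$ is
therefore analytic along any compact analytic family of nondegenerate
black holes, once $m$ is large.

{\it The Cauchy horizon.---}
Fix $\tau_1<\tau_{\max}$. Take $m$ so large that $\omega=\omega_m$
exists and $0<-{\rm Im}\,\omega<\kappa_+/2$ for all
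$\tau\in[0,\tau_1]$. Continue the mode through the event horizon. For
$\tau>0$, Eq.~(\ref{frob}) shows that near ${\cal CH}$
\begin{equation}\label{CH}
\psi=e^{-i\omega u+im\varphi_1^-}\,\Theta\,
\Big[A_1(r)+T\,(r-r_-)^{i(\omega-m\Omega_-)/\kappa_-}A_2(r)\Big].
\end{equation}
Here $\Omega_-=a(1-\lambda x_-)/(x_-+b)$, the functions $A_1,A_2$ are
analytic, and $A_2(r_-)=1$. The exponent has real part
$\beta=-{\rm Im}\,\omega/\kappa_-\in(0,1/2)$. If $T\neq0$, then
$|\partial_r\psi|^2$ grows like $(r-r_-)^{2\beta-2}$ on the dense set
$\nu_1\neq0$, and this is not integrable. Part (a) of Theorem~2 thus
reduces to showing that $T\neq0$.

We do this by deforming the black hole to $\tau=0$. Let $z=x$ in odd
$D$ and $z=r$ in even $D$. The radial equation can be written as
\begin{equation}\label{poly}
({\cal A}\,\partial_z)^2R+{\cal B}R=0,\qquad
{\cal A}=2U\Delta\,\frac{dz}{dx},\qquad
{\cal B}=2Mc^2U-U^2Y_0^2-(UQ-2Mx)UK .
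\end{equation}
Both ${\cal A}$ and ${\cal B}$ are polynomials in $z$, with
coefficients continuous on $0\leq\tau\leq\tau_1$. Let $R$ be the
interior solution that is smooth across the event horizon, and let
$R_-$ be the solution that is smooth across ${\cal CH}$. Normalize each
so that its Frobenius series has leading coefficient one. Their
Wronskian
${\cal T}(\tau)={\cal A}\,(R\,\partial_zR_--R_-\partial_zR)$ is
analytic for $\tau>0$, and it vanishes exactly when $T$ does.

At $\tau=0$ we have $U=r^{D-3}$. Then ${\cal A}$ has a simple zero at
$z=0$ with negative slope, and ${\cal B}(0)=0$. For small $\tau>0$ we
have ${\cal A}(0)>0$, so this zero moves to the Cauchy horizon $z_-$.
The exponents $\pm\rho$ there obey
$\rho^2=-{\cal B}(z_-)/[\partial_z{\cal A}(z_-)]^2$ and tend to zero
with $\tau$. The Frobenius recursion divides by $j(j+2\rho)$ with
$j\geq1$, and the other zeros of ${\cal A}$ stay away from $z_-$. Hence
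$R_-$ converges, as $\tau\to0$, to the solution that is analytic at
$z=0$. So ${\cal T}$ extends continuously to $\tau=0$.

We claim that ${\cal T}(0)\neq0$ for large $m$. Suppose instead that
$R$ is analytic at $z=0$. At $\tau=0$ we have $K=\mu^2+(D-3)m/x$, and
so
\[
{\cal B}=U^2\Big[\omega^2x-\frac{\Delta}{x}\big(m(m+D-3)+\mu^2x\big)\Big]
=m^2{\cal B}_0\,[1+O(1/m)],\qquad
{\cal B}_0=U^2\Big(\Omega^2x-\frac\Delta x\Big).
\]
This holds uniformly on a complex neighborhood of $[0,z_+]$. The
polynomial ${\cal B}_0$ vanishes at $z=0$ and is positive on $(0,z_+]$.

The variable defined by $d\zeta=-dz/{\cal A}$ maps $(0,z_+)$ onto the
real line, and $R_{\zeta\zeta}+{\cal B}R=0$. As before, $z(\zeta)$ is
holomorphic in a strip about the real axis and in half-planes at both
ends. The function $L=\partial_\zeta\ln{\cal B}_0$ tends exponentially
to a positive constant at $-\infty$ and to zero at $+\infty$.

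Choose a smooth positive function $\chi(s)$ whose logarithmic
derivative is nonnegative, exceeds $-L(s)$ everywhere, vanishes for
$s\ll0$, and equals $1/s$ for $s\gg0$. Then $\chi_s+\chi L$ lies
between two positive constants. On the contour
$\zeta=s+i\theta\chi(s)$ we have, uniformly in $s$,
\[
\arg(\zeta_s{\cal B})=\theta\,(\chi_s+\chi L)+O(\theta^2)+O(1/m).
\]
This lies in $(0,\pi)$ if we first take $\theta>0$ small and then $m$
large. As $s\to-\infty$, $R$ is bounded and $R_s\to0$ exponentially. As
$s\to+\infty$, $R$ behaves as $\exp(i\omega r_+^{D-2}\zeta)$, which
decays exponentially for large $m$. Integration by parts therefore
gives
\begin{equation}\label{contra}
\int\frac{|R_s|^2}{\zeta_s}\,ds=\int\zeta_s{\cal B}\,|R|^2\,ds .
\end{equation}
The imaginary part of the left side is nonpositive, and that of the
right side is positive. This contradiction proves the claim.

Thus ${\cal T}$ is nonzero near $\tau=0$ and analytic on $(0,\tau_1]$,
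so it has finitely many zeros there. Let $E$ be the set of $\tau$ for
which (a) fails. It is finite in $(0,\tau_1]$, as asserted.

For $D=5$ there are no exceptions. In this case ${\cal A}$ is a cubic
with leading coefficient $-2\lambda$ and roots $x_-,x_+,x_c$, and
${\cal B}=\lambda\mu^2x^4+O(x^3)$. The only other singular point is
$x=\infty$. It is regular, and its exponents solve
$4\lambda\rho_\infty(\rho_\infty+2)+\mu^2=0$, so they do not depend on
$m$.

Let $\rho_H=\pm iP/(2r\Delta')$ be the exponents selected by smoothness
at the three horizons. If $T=0$, then $R\prod_H(x-x_H)^{-\rho_H}$ is
entire and of polynomial growth, hence a polynomial. Comparison at
infinity shows that ${\rm Im}\sum_H\rho_H$ is bounded independently of
$m$. On the other hand, (\ref{g}), (\ref{between}) and (\ref{lead})
give $\pm P/r=mc_0(x-x_0)\sqrt g+O(1)$ at all three horizons, with the
selected signs. Since $g=2M/[(x+b_2)(x_0+b_2)^2]$, we find
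\begin{equation}\label{five}
\sum_H\rho_H=\frac{i\,mc_0\sqrt{2M}}{x_0+b_2}
\sum_H\frac{(x_H-x_0)\sqrt{x_H+b_2}}{{\cal A}'(x_H)}+O(1).
\end{equation}
The last sum is $-1/(2\lambda)$ times the second divided difference of
\[
(x+b_2)^{3/2}-(x_0+b_2)(x+b_2)^{1/2}.
\]
This function is strictly convex, so the sum is nonzero. The imaginary
part of (\ref{five}) is therefore unbounded in $m$, and $T\neq0$ for
all large $m$. This completes the proof of (a).

For (b), choose a countable base of one-sided neighborhoods $O$ of the
points of ${\cal C}$, all in the domain of dependence. For each $O$ and
each integer $N$, consider the smooth data whose solution obeys
$\|\psi\|_{H^1(O)}\leq N$. This set is closed, because solutions depend
continuously on their data on compact subsets of $O$. It has empty
interior, because adding any nonzero multiple of the mode in (a) makes
the norm infinite. The union of these sets is meager, and this proves
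(b). For real fields one adds, for each $O$, whichever of the real and
imaginary parts of the mode is singular there.

{\it Summary.---}
Every nondegenerate Kerr--de Sitter black hole, in any dimension and
with any spins, has infinitely many scalar quasinormal modes whose
damping rates tend to $\gamma/2$, where
\begin{equation}
0<\frac\gamma2<\frac{\kappa_+}2<\frac{\kappa_-}2\ ,
\end{equation}
the last inequality applying when there is a Cauchy horizon. For these
black holes, the relaxation bound of \cite{Hod07} and the spectral
inequality of \cite{Hod20} thus hold strictly, as consequences of the
classical wave equation. This establishes the spectral criterion for
the whole Myers--Perry--de Sitter family, as suggested in \cite{Davey}.

We have also passed from the spectral criterion to the singularity
itself. Generic smooth waves have infinite local energy at the Cauchy
horizon of every doubly spinning five-dimensional black hole. In every
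other dimension they do so for all but isolated values of the overall
rotation, whatever the ratios of the spins.

Two limits should be kept in mind. For $D\neq5$ we have not excluded
the isolated exceptional values in Theorem~2, although Theorem~1 holds
at them too. And the results concern a linear scalar field on a fixed
vacuum background, so they do not prove the nonlinear conjecture.

\begin{thebibliography}{99}
\bibitem{Notebox} Equation (\ref{box}) can be checked directly. For
$M=0$ it is the static de Sitter wave operator in confocal coordinates.
The radii in the rotation planes are
$Z_i^2=(x+b_i)\nu_i^2/(1+\lambda b_i)\propto\prod_l(x_l+b_i)$, and
$1-\lambda\sum_iZ_i^2\propto\prod_l(1-\lambda x_l)$, so the terms in
$m^2$ and $\omega^2$ follow by partial fractions. The Kerr--Schild term
of \cite{GLPP} adds $-(r{\cal U})^{-1}\hat k\circ2Mr\circ\hat k$, where
$\hat k=\partial_r+iP/Q$. Passing to the coordinates of (\ref{metric})
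removes the first-order term in $P$ and turns ${\cal L}^0$ into
${\cal L}$ in the radial summand.
\end{thebibliography}

\end{document}
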